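\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\res}{\mathbin{\llcorner}}

\title[$C^1$ solutions to the special Lagrangian equation]{Minimality of gradient graphs for $C^1$ viscosity solutions to the special Lagrangian equation in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{35B65; 35J60; 49Q15; 53D12.}
\keywords{Special Lagrangian equation, viscosity solutions, integral currents.}

\begin{abstract}
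In dimension three, every $C^1$ viscosity solution of the special Lagrangian equation is shown to have an area-minimizing gradient graph. No convexity, Sobolev regularity or finiteness of area is assumed. As a consequence, the $C^{1,1/3+}$ regularity conjecture of Wang and Yuan holds outside a closed set of Hausdorff dimension at most one. The main step is topological: a $C^1$ function whose middle Hessian eigenvalue is negative in the viscosity sense has no mountain pass.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns viscosity solutions of the special Lagrangian equation
\begin{equation}\label{eq:slag}
F(D^2u)=\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta ,
\end{equation}
with constant phase $\Theta$ and eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. For a $C^2$ solution, Harvey and Lawson \cite{HL} showed that the gradient graph $\Gamma_u=\{(x,Du(x))\}\subset\R^n\times\R^n=\mathbb C^n$ is calibrated by $\operatorname{Re}(e^{-i\Theta}\dd z)$, where $\dd z=\dd z_1\wedge\dots\wedge\dd z_n$. It therefore minimizes area. We ask when this remains true for viscosity solutions.

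Viscosity solutions are analytic if $|\Theta|\ge(n-2)\pi/2$ \cite{WaY,WY2}, or if they are convex \cite{CSY}. At subcritical phases they can be singular already in dimension three. Nadirashvili and Vl\u{a}du\c{t} \cite{NV} found solutions that are exactly $C^{1,1/3}$, and Wang and Yuan \cite{WY1} found solutions that are exactly $C^{1,1/(2m-1)}$. The gradient graphs of these examples are area-minimizing. In contrast, Mooney and Savin \cite{MS} constructed a Lipschitz solution whose gradient jumps across a surface and whose gradient graph is not minimal. Such examples exist at all subcritical phases \cite{MSh}. Two questions arise.

\begin{problem}[\cite{MSh,Fan}]\label{prob:min}
Is the gradient graph of a $C^1$ viscosity solution area-minimizing?
\end{problem}

\begin{problem}[\cite{WY1}]\label{prob:WY}
In dimension three, is every $C^{1,\alpha}$ viscosity solution with $\alpha>1/3$ analytic?
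\end{problem}

Mooney and Shankar \cite{MSh} asked the first question for semi-convex solutions. Fan \cite{Fan} proposed $C^1$ as the natural condition for minimality in his geometric regularity problem. He answered both questions in dimension three for solutions that are semi-convex and in $W^{2,1}$. The analogue of Problem \ref{prob:WY} fails for $n\ge5$ \cite{BOS}.

We solve Problem \ref{prob:min} in dimension three with no further hypothesis.

\begin{theorem}[Minimality of the gradient graph]\label{thm:main}
Let $u\in C^1(B_1)$ be a viscosity solution of \eqref{eq:slag} on $B_1\subset\R^3$. Then $\Gamma_u$ is rectifiable and has locally finite area. With multiplicity one, it is an integral cycle in $B_1\times\R^3$ calibrated by $\operatorname{Re}(e^{-i\Theta}\dd z)$. Consequently $\Gamma_u$ is area-minimizing, $u\in W^{2,1}_{\rm loc}(B_1)$, and $\Gamma_u$ is an analytic submanifold outside a closed set of Hausdorff dimension at most one.
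\end{theorem}

\begin{theorem}\label{thm:reg}
If moreover $u\in C^{1,\alpha}(B_1)$ with $\alpha>1/3$, then $u$ is analytic near $x$ if and only if $\Gamma_u$ is a smooth submanifold near $(x,Du(x))$. In particular, $u$ is analytic outside a closed set of Hausdorff dimension at most one. This set is empty when $u$ is semi-convex.
\end{theorem}

\begin{remark}
By \cite{MS}, one cannot replace $C^1$ by Lipschitz in Theorem \ref{thm:main}. The theorem also covers singular solutions that are neither semi-convex nor semi-concave. We give one in Section \ref{sec:example}.
\end{remark}

\begin{remark}
We do not settle Problem \ref{prob:WY} completely. What remains is to decide whether a three-dimensional special Lagrangian current that is a $C^{\alpha}$ graph, $\alpha>1/3$, can have a singular point. Our arguments are specific to dimension three.
\end{remark}

Let us describe the proof. The arguments of \cite{CSY,MSh,Fan} begin by rotating $\Gamma_u$ into a Lipschitz graph, which requires semi-convexity. Here $\Gamma_u$ is at first only a topological manifold, and the viscosity inequalities speak only about local extrema of $u$ minus a test function. The missing information concerns the other critical points.

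Let $U$ be a neighborhood of $x_0$. We call $x_0$ a \emph{pass} of $f$ in $U$ if $U\cap\{f<f(x_0)\}$ is the union of two disjoint relatively open sets, the \emph{sides}, each of which has $x_0$ in its closure.

\begin{theorem}\label{thm:pass}
Let $f$ be a $C^1$ function on an open subset of $\R^3$ with $\lambda_2(D^2f)\le-c<0$ in the viscosity sense. Then $f$ has no pass.
\end{theorem}

This is immediate for $C^2$ functions and false for Lipschitz functions. Indeed, the semi-concave example of \cite{MS}, minus a suitable quadratic, has passes on its saddle-shaped crease. Our proof is suggested by that example. We approximate $f$ by minima of quadratics. A pass persists when we subtract $p\cdot x$, and it must then lie on a crease. The set of slopes $p$ that creases can account for has volume at most
\[
(\text{largest jump of the gradient})^3\times(\text{total curvature of the creases involved}).
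\]
A linking argument bounds the second factor, in the spirit of Shefel's theory of saddle surfaces \cite{Sh}. The first factor tends to zero because $f\in C^1$.

Next, a double obstacle problem gives smooth approximations of $u$ whose Hessian minors of order at most two are bounded in $L^1$. Their graphs converge to a cycle $T$ supported on $\Gamma_u$, possibly of infinite mass. Theorem \ref{thm:pass} and Morse theory bound the remaining component of $T$ by the number of local maxima of $u$ minus quadratics, and at those points the equation applies. This one inequality gives both the finiteness of the mass and the phase of the tangent planes, including the vertical ones.

\bigskip
\noindent{\bf Organization.} Section \ref{sec:pre} collects facts about the inequality $\lambda_2<0$. Theorem \ref{thm:pass} is proved in Section \ref{sec:pass}. The calibrated current is constructed in Section \ref{sec:min}. Section \ref{sec:proofs} completes the proofs of Theorems \ref{thm:main} and \ref{thm:reg}.

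\section{Preliminaries}\label{sec:pre}

From now on $n=3$. By \cite{WaY,WY2} we may assume $|\Theta|<\pi/2$. Homology and linking numbers are taken mod $2$.

\subsection{Admissible functions}
A continuous function $f$ is \emph{$\delta$-admissible} if $\lambda_2(D^2\phi(x))\le-3\delta$ whenever a $C^2$ function $\phi$ touches $f$ from below at $x$. It is \emph{admissible} if this holds for some $\delta>0$. Adding an affine function preserves these properties.

\begin{lemma}\label{lem:adm}
If $u$ is a viscosity solution of \eqref{eq:slag} and $F(Q)>\Theta+\pi$, then $u-\frac12Qx\cdot x$ is admissible.
\end{lemma}
\begin{proof}
Choose $\delta$ so that $Q'=Q-3\delta I$ has $F(Q')>\Theta+\pi$. If $\lambda_2(M-Q)>-3\delta$, then $M\ge Q'$ on a plane. By interlacing, $\lambda_1(M)\ge\lambda_2(Q')$ and $\lambda_2(M)\ge\lambda_3(Q')$. Hence $F(M)>F(Q')-\pi>\Theta$, so $M$ is not the Hessian of a function touching $u$ from below.
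\end{proof}

\begin{lemma}\label{lem:descent}
Let $f$ be $\delta$-admissible near a closed planar disc $D\subset\R^3$, and let $z\in D$. There is a compact connected set $C\subset D$ that contains $z$, meets the circle $\partial D$, and satisfies
\[
f(x)\le f(z)-\delta|x-z|^2\qquad\text{for }x\in C .
\]
\end{lemma}
\begin{proof}
Let $h=f+\delta|x-z|^2$ and let $P$ be the plane of $D$. Suppose that the component of $z$ in $D\cap\{h\le h(z)\}$ misses $\partial D$. Then it lies in a compact, relatively open subset of $D\cap\{h\le h(z)\}$ that misses $\partial D$. Thus $h|_P$ has a local minimum at some $x_0$. For large $N$, the function $h+|x-x_0|^4+N\operatorname{dist}(x,P)^2$ has a local minimum near $x_0$. This gives a test function for $f$ with $\lambda_2\ge-2\delta-o(1)$, a contradiction.
\end{proof}

We call such a set $C$ a \emph{descent} from $z$. As for any continuum, each component of $C\setminus\{z\}$ has $z$ in its closure.

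\subsection{Piecewise quadratic approximation}
Approximations of the following kind go back to Bungart \cite{Bu} and S\l odkowski \cite{Sl}. We also need control of the gradient.

\begin{lemma}\label{lem:quad}
Let $f\in C^1$ be $2\delta$-admissible near a compact set $K$, and let $\omega>0$. There is a function $g$ with $|g-f|<\omega$ near $K$ that is locally the minimum of finitely many quadratic polynomials $q$, each satisfying
\begin{equation}\label{eq:good}
\lambda_2(D^2q)<-3\delta,\qquad |Dq-Df|<\omega
\end{equation}
where it is used. In particular $g$ is $\delta$-admissible.
\end{lemma}
\begin{proof}
Fix a small open neighborhood $U$ of $K$ and put $\ep=\omega/2$. Let $h$ be continuous on $\overline U$ with $f+\ep\le h\le f+3\ep$, equal to $f+\ep$ near $\partial U$ and to $f+3\ep$ near $K$. Let $\mathcal G$ be the class of functions $g>f$ on $\overline U$ that are locally the minimum of $h$ and finitely many quadratics satisfying \eqref{eq:good}. It contains $h$ and is closed under minima. Its infimum $G$ is upper semicontinuous.

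Suppose $\max(G-f)\ge2\ep$. This maximum is attained only in the interior. The theorem on sums \cite[Theorem 3.2]{CIL} and the continuity of $Df$ then give a quadratic $q$ that touches $G$ strictly from above at a point $x_0\in U$ with $G(x_0)>f(x_0)$, and that satisfies \eqref{eq:good} near $x_0$. Take a small ball $B$ about $x_0$. By compactness there are $g\in\mathcal G$ and $\sigma>0$ with $g<q-\sigma$ on $\partial B$ and $q-\sigma>f$ on $\overline B$. Replacing $g$ by $\min(g,q-\sigma)$ in $B$ gives a member of $\mathcal G$ that is smaller than $G$ at $x_0$, which is absurd.

So $G<f+2\ep$. By compactness some $g\in\mathcal G$ satisfies $g<f+2\ep$, and then $g<h$ near $K$.
\end{proof}

\section{Absence of mountain passes}\label{sec:pass}

Assume that Theorem \ref{thm:pass} is false. Write $x=(x',t)\in\R^2\times\R$, and call a set \emph{horizontal} if $t$ is constant on it.

\subsection{A pass of least order}
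Consider triples $(f,x_0,D)$, where $D\subset\R^2$ is a closed disc, $f$ is $C^1$ and admissible near $D\times I$ for some compact interval $I$, and $x_0=(x_0',t_0)$ is a pass of $f$ in $D\times I$. For $s>0$, an \emph{$s$-end} is a component of
\[
\{x\in D\times\{t_0\}: f(x)+s|x-x_0|^2<f(x_0)\}
\]
that has $x_0$ in its closure.

Let $s$ be small. Descents of $f+s|x-x_0|^2$ that start in an $s$-end $G$ stay in $G$. Letting their starting points tend to $x_0$ and taking a Hausdorff limit, we see that $G\cup\{x_0\}$ contains a descent from $x_0$. In the same way, each side of the pass, together with $x_0$, contains a horizontal descent of $f$ from $x_0$. It follows that:
\begin{itemize}
\item the number of $s$-ends is bounded, since each reaches a definite depth and $f$ is Lipschitz;
\item each $s$-end contains an $s'$-end if $s<s'$ are small;
\item each side contains an $s$-end.
\end{itemize}
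So the number of $s$-ends is a constant $m\ge2$ for small $s>0$. We call it the \emph{order} of the triple.

Choose a triple $(f_0,x_0,D)$ of least order $m$, and normalize $x_0=0$, $f_0(0)=0$. A pass is a critical point, so $Df_0(0)=0$. Fix a small $s$ and put
\[
f=f_0+2s|x|^2 .
\]
Fix $\delta>0$ such that $f$ is $2\delta$-admissible. All descents below refer to this $\delta$. Let $G_1,\dots,G_m\subset D$ be the $s$-ends. Each $G_i$ contains exactly one $2s$-end $G_i'$. The relative boundaries of the $G_i$ lie in
\[
Z=\{x'\in D: f(x',0)\ge s|x'|^2\}.
\]
Choose a compact connected semi-algebraic set $K_i\subset G_i'$ that is a neighborhood in $D$ of the compact set $G_i'\cap\partial D\cap\{f(\cdot,0)\le-\delta|x'|^2\}$. We call the $K_i$, and their vertical translates, \emph{seeds}.

We shall work with $\delta$-admissible functions $g$ such that
\begin{equation}\label{eq:close}
|g(x',t)-f(x',0)|\le\eta\qquad\text{on }D\times I .
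\end{equation}
Let $D_r=\{|x'|\le r\}$. If first $\ep$ and then $\eta$ are small, $D_{2\ep}$ lies in the interior of $D$ and misses the seeds, and every such $g$ has the following properties.
\begin{enumerate}
\item[(a)] $g<-\eta$ on the seeds.
\item[(b)] A horizontal descent from a point of $D_{2\ep}\times I$ meets $\partial D\times I$ only in the seeds.
\item[(c)] If $g(z)\le\eta$ and $|z'|\ge\ep$, a horizontal descent from $z$ misses $Z\times I$.
\end{enumerate}
Property (a) is clear. For (b), as $\ep,\eta\to0$ such descents subconverge to a descent $C$ of $f(\cdot,0)$ from $0$, and $C\setminus\{0\}\subset\bigcup G_i'$. For (c), a common point $x$ would satisfy $s|x'|^2+\delta|x'-z'|^2\le2\eta$.

For a nonempty proper subset $S\subset\{1,\dots,m\}$, put $K_S=\bigcup_{i\in S}K_i$ and $G_S=\bigcup_{i\in S}G_i$. Define
\[
w_S[g](t)=\inf\Big\{\max_{C}g(\cdot,t):\ C\subset D\text{ a continuum meeting }K_S\text{ and }K_{S^c}\Big\}.
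\]
This is continuous in $t$ and in $g$. Since $w_S[f](0)=0$, we have $|w_S[g]|\le\eta$.

\begin{lemma}\label{lem:split}
Let $c=\min_Iw_S[g]=w_S[g](t^*)$. Then $\{g<c\}\cap(D\times I)$ is the disjoint union of relatively open sets $V,W$ with the following properties.
\begin{enumerate}
\item[(i)] A point with $|x'|\le2\ep$ lies in $V$ if and only if a horizontal path in $\{g<c\}$ joins it to $K_S\times I$.
\item[(ii)] A point with $|x'|\ge\ep$ lies in $V$ if and only if $x'\in G_S$.
\item[(iii)] There is a point $x^*\in\overline V\cap\overline W$ in $D_\ep\times\{t^*\}$, and $g(x^*)=c$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (b), each point of $\{g<c\}$ over $D_{2\ep}$ is joined horizontally in $\{g<c\}$ to $K_S$ or to $K_{S^c}$. By the definition of $c$ it is not joined to both, and both conditions are open. By (c), rule (ii) is locally constant and agrees with rule (i) where $\ep\le|x'|\le2\ep$. This defines $V$ and $W$.

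By compactness, some continuum $C\subset\{g\le c\}$ at height $t^*$ meets $K_S$ and $K_{S^c}$. Its points with $|x'|\le2\ep$ lie in $\overline V\cup\overline W$ by Lemma \ref{lem:descent}. Its points with $|x'|>\ep$ avoid $Z$, so rule (ii) gives them a locally constant label, compatible with $\overline V$ and $\overline W$. Both labels occur and $C$ is connected. Hence $C$ contains a point of $\overline V\cap\overline W$ with $|x'|\le\ep$. This point is not in $V\cup W$, so $g=c$ there.
\end{proof}

The minimality of $m$ lets us pass to a single seed.

\begin{lemma}\label{lem:one}
There is an arbitrarily short compact interval $I\ni0$ on which $w_{\{1\}}[f]$ attains its minimum only at interior points.
\end{lemma}
\begin{proof}
Let $S$ index the $G_i$ contained in one side of the original pass, and work on a short interval about $0$. A horizontal continuum from $K_S$ to $K_{S^c}$ contains a point where $f_0\ge0$. Next, use as a competitor the vertical translates of two descents from $0$, one ending in $K_S$ and one in $K_{S^c}$. Since $f\in C^1$ and $Df(0)=0$, these two observations give
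\[
2st^2\le w_S[f](t)\le o(|t|).
\]
So for small $a\ne0$, the function $w_S[f](t)-at$ attains its minimum at some $t_a$ with $at_a>0$ and $|t_a|\le|a|/2s$.

Lemma \ref{lem:split} gives a pass of $f-at$ at height $t_a$ and at the level $w_S[f](t_a)-at_a$. For small $s'>0$, each of its $s'$-ends contains a seed, by (a) and (b). Its order is at least $m$, so the $m$ seeds lie in different $s'$-ends. Letting $s'\downarrow0$, we see that they lie in different components of $\{f(\cdot,t_a)<w_S[f](t_a)\}$. Therefore
\[
w_{\{1\}}[f](t_a)\ge w_S[f](t_a)>0=w_{\{1\}}[f](0).
\]
Take $I=[t_{-a},t_a]$ with $a>0$.
\end{proof}

Fix such an $I$, so short that $f$ satisfies \eqref{eq:close} with $\eta/2$. Choose compact intervals $I''\subset\operatorname{int}I'$ and $I'\subset\operatorname{int}I$, with all minimum points of $w_{\{1\}}[f]$ interior to $I''$. Fix $\rho>0$ such that $4\rho$ is less than $\ep$, than $\operatorname{dist}(I'',\partial I')$, and than the distance from $D_{2\ep}\times I'$ to $\partial(D\times I)$.

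Let $g$ be given by Lemma \ref{lem:quad} on $D\times I$, and put $g_p=g-p\cdot x$ for $|p|\le r_0$. Here $r_0$ is small and fixed, and $\omega$ will tend to zero. Lemma \ref{lem:split} with $S=\{1\}$ yields levels $c_p$, sets $V_p,W_p$ and passes $x_p\in D_\ep\times I''$. We may assume that $|g_p-g_{\tilde p}|$ and $|c_p-c_{\tilde p}|$ are less than $\delta\rho^2/2$. All the data are semi-algebraic, so we may take $p\mapsto x_p$ semi-algebraic. Set
\[
V=(D\times I')\cap\bigcup_pV_p,\qquad W=(D\times I')\cap\bigcup_pW_p .
\]

\begin{lemma}\label{lem:unlink}
The sets $V$ and $W$ are disjoint. Closed curves $\gamma_V\subset V$ and $\gamma_W\subset W$ lying in $D_{2\ep}\times\operatorname{int}I'$ have linking number zero.
\end{lemma}
\begin{proof}
By (ii), $V_p\cap W_{\tilde p}$ lies over $D_\ep$. Suppose it contains a point $z$ with height in $I'$. On some plane through $z$ the difference $g_p-g_{\tilde p}$ is constant. A descent from $z$ in a disc of radius $\rho$ in this plane therefore stays in $V_p\cap W_{\tilde p}$. It reaches a point where $g_p<c_p-\delta\rho^2$. A horizontal descent of $g_p$ from that point lies in both $\{g_p<c_p\}$ and $\{g_{\tilde p}<c_{\tilde p}\}$, hence in $V_p\cap W_{\tilde p}$. But it reaches $\partial D\times I$, a contradiction.

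For the second claim fix $k\in K_1$. By (i), each point of $\gamma_V$ lies in a set $O\times J\subset V$, where $J$ is an open interval and $O\subset D$ is relatively open, connected and contains $k$. Divide $\gamma_V$ into arcs, each lying in such a set. Close up each arc inside its set, using horizontal paths to the segment $\{k\}\times I'$ and a piece of that segment. This shows that $\gamma_V$ is homologous in $V$ to a finite sum of horizontal closed curves.

A horizontal closed curve in $V$ has winding number zero about each point of $W$ in its plane, because a descent joins that point to $\partial D$ within $W$. So it bounds in the complement of $\gamma_W$.
\end{proof}

\subsection{The passes lie on creases}
Fix $p$ and let $\ell(x)=p\cdot x+c_p$. Near $x_p$ we have $g=\min_iq_i$, where the $q_i$ satisfy \eqref{eq:good} and $q_i(x_p)=\ell(x_p)$. We let this family depend only on the point $x_p$.

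In a small ball about $x_p$, each set $\{q_i<\ell\}$ is connected. It is one side of a smooth surface if $Dq_i(x_p)\ne p$. Otherwise it is an open symmetric cone containing a punctured plane, since $\lambda_2(D^2q_i)<0$. So each of these sets lies in $V_p$ or in $W_p$, and both cases occur. Two of them meet unless the vectors $Dq_i(x_p)-p$ are nonzero and point in opposite directions. Hence there is a unit vector $\nu$ such that $Dq_i(x_p)-p$ is a positive multiple of $\nu$ for the sets in $V_p$, and a negative multiple for those in $W_p$.

Let $q_+$ and $q_-$ maximize and minimize $\nu\cdot Dq_i(x_p)$, with ties broken by a fixed ordering. This unordered pair depends only on the point $x_p$. The crease $\Sigma=\{q_+=q_-\}$ is a smooth surface near $x_p$ with normal $\nu$. At $x_p$, put
\[
J=|Dq_+-Dq_-|\le2\omega,\qquad H_\pm=D^2q_\pm|_{\nu^\perp},\qquad \mathrm{II}=(H_+-H_-)/J .
\]
Then $\mathrm{II}$ is the second fundamental form of $\Sigma$, and each of $H_\pm$ has a negative eigenvalue.

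We have $p=\Phi(x_p,\sigma)$ for some $\sigma\in(0,1)$, where
\[
\Phi:\Sigma\times(0,1)\to\R^3,\qquad\Phi(x,\sigma)=\sigma Dq_+(x)+(1-\sigma)Dq_-(x).
\]
Since $V_p\cap W_p=\emptyset$, we have $q_\pm\ge\ell$ on $\Sigma$ near $x_p$. Therefore $H=\sigma H_++(1-\sigma)H_-\ge0$. The Jacobian of $\Phi$ at $(x_p,\sigma)$ is $J\det H$. By Sard's theorem we may discard a null set of slopes $p$ and assume $H>0$. Now
\[
H_+=H+(1-\sigma)J\,\mathrm{II},\qquad H_-=H-\sigma J\,\mathrm{II}.
\]
So $JH^{-1}\mathrm{II}$ has one eigenvalue less than $-1$ and one greater than $1$. This gives $\det H\le J^2|\det\mathrm{II}|$. Let $\mathcal P$ be the set of the remaining points $x_p$. Applying the area formula to each of the finitely many pairs of quadratics, we obtain
\begin{equation}\label{eq:cubic}
|B_{r_0}|\le8\omega^3\int_{\mathcal P}|\det\mathrm{II}|\,\dd\mathcal H^2 .
\end{equation}

\subsection{The total curvature of the creases}

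\begin{lemma}\label{lem:gauss}
There is $n_0$, independent of $\omega$, such that for each unit vector $e$ at most $n_0$ points of $\mathcal P$ have $\nu=e$.
\end{lemma}
\begin{proof}
Let $x=x_p$ be such a point and let $P=x+e^\perp$. Choose a point $o$ from a fixed finite net with $|x-o|<\rho/4$. Let $\mathcal C$ be the cylinder of radius $\rho$ about $o+\R e$.

For $\xi\perp e$ we have $(q_\pm-\ell)(x+\xi)=\frac12H_\pm\xi\cdot\xi$. So $P$ contains two short segments through $x$ that lie, apart from $x$, in $V_p$ and in $W_p$ respectively. Prolong their four ends by paths in $P$ that follow descents closely, until they first meet $\mathcal C$. We get paths
\[
a\subset V\cup\{x\},\qquad b\subset W\cup\{x\},
\]
which meet only at $x$ and cross there. Their endpoints therefore alternate on the circle $P\cap\mathcal C$. At these endpoints $g_p<c_p-\delta\rho^2/4$. The Lipschitz constant of $g_p$ is bounded independently of $\omega$. So there is a fixed $r\in(0,\rho/10)$ such that the balls of radius $10r$ about the endpoints of $a$ lie in $V$, and those about the endpoints of $b$ lie in $W$.

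If the number of points exceeds a constant $n_0$ depending only on the net and on $r$, then two of them, $x\ne\tilde x$, have the same $o$ and have corresponding endpoints within distance $r$. The endpoints of $\tilde a$ and $b$ then alternate when projected along $e$. We cannot have $P=\tilde P$, since $\tilde a\subset V\cup\{\tilde x\}$ and $b\subset W\cup\{x\}$ are disjoint. Assume that $\tilde P$ lies above $P$ in the direction $e$.

Join corresponding endpoints by short arcs on $\mathcal C$. This produces a closed curve $\gamma_V$ from $a,\tilde a$ and a closed curve $\gamma_W$ from $b,\tilde b$. Near $x$ and $\tilde x$, push $\gamma_V$ slightly in the direction $-e$ and $\gamma_W$ in the direction $e$. Then $\gamma_V\subset V$ and $\gamma_W\subset W$. In the projection along $e$, the curve $\gamma_V$ passes over $\gamma_W$ exactly where $\tilde a$ crosses $b$. In general position the number of these crossings is odd. So the curves are linked, contrary to Lemma \ref{lem:unlink}.
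\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:pass}.} By Lemma \ref{lem:gauss} and the area formula for the Gauss map, the integral in \eqref{eq:cubic} is at most $4\pi n_0$. Letting $\omega\to0$ gives $|B_{r_0}|=0$, a contradiction. \hfill\qed

\subsection{Superlevel sets}

\begin{proposition}\label{prop:acyclic}
Let $f\in C^1$ be admissible near a closed ball $\overline B$. Then $\overline B\cap\{f>c\}$ has no homology in positive degrees, for every $c$.
\end{proposition}
\begin{proof}
This set is homotopy equivalent to the open set $X^c=B\cap\{f>c\}$. By Lemma \ref{lem:descent} the complement of $X^c$ is connected, so $H_2(X^c)=0$.

Suppose a $1$-cycle $z$ does not bound in $X^c$. Lowering $c$, we may assume that $z$ bounds in $X^{c'}$ for every $c'<c$. Let
\[
E=\R^3\setminus X^c,\qquad E^-=\{f<c\}\cup(\R^3\setminus\overline B).
\]
By Lemma \ref{lem:descent}, $E^-$ is dense in $E$. We claim that for each $x\in E$ and each small ball $U$ about $x$, the points of $E^-$ close to $x$ lie in one component of $E^-\cap U$.

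Only the case $x\in\overline B$, $f(x)=c$ needs proof. By Lemma \ref{lem:descent}, each component of $U\cap\{f<c\}$ that meets $\frac12U$ contains a ball of definite size, so there are finitely many. By Theorem \ref{thm:pass}, exactly one of them has $x$ in its closure. If $x\in\partial B$, a descent in the tangent plane shows that this component meets $\R^3\setminus\overline B$. The claim follows.

By Alexander duality, every neighborhood of $E$ contains a closed curve that links $z$. By the claim and compactness, we can replace it by a nearby closed curve in $E^-$ that still links $z$. This curve misses $X^{c'}$ for some $c'<c$. Since $z$ bounds in $X^{c'}$, we have a contradiction.
\end{proof}

\section{Minimality of the gradient graph}\label{sec:min}

Let $u$ be as in Theorem \ref{thm:main}. After shrinking and rescaling, we may assume that $u$ is a $C^1$ solution near $\overline B_1$. We use coordinates $(x,y)$ on $B_1\times\R^3$, and the notation of \cite{Fe} for currents.

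\subsection{A cycle supported on the graph}

\begin{lemma}\label{lem:alg}
Let $N$ be a symmetric matrix. Suppose that $\operatorname{tr}N=0$, or that $\operatorname{tr}N$ and $F(N+\tan\Theta\,I)-\Theta$ have opposite signs, zero being allowed. Then
\[
|N|+|\cof N|\le C\big(C-\sigma_2(N)\big),\qquad C=C(\Theta).
\]
\end{lemma}
\begin{proof}
If $\operatorname{tr}N=0$, then $-\sigma_2(N)=|N|^2/2$. Otherwise we may assume by symmetry that $\operatorname{tr}N<0$ and $F(N+\tan\Theta\,I)\ge\Theta$. Let $a_1\ge a_2\ge-L$ be the eigenvalues of $N$, and put $\theta_i=\arctan(a_i+\tan\Theta)$. Since $a_1+a_2\le L$, only large $L$ matters. In that case $\theta_1+\theta_2\ge\Theta+\pi/2-C/L$. This gives $a_2\ge-C/L$ and $a_1\ge c(\Theta)>0$. Hence
\[
-\sigma_2(N)=L(a_1+a_2)-a_1a_2\ge\tfrac34L(a_1+a_2)\ge\tfrac38La_1,
\]
while $|N|+|\cof N|\le CLa_1$.
\end{proof}

\begin{proposition}\label{prop:approx}
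There are smooth functions $u_j\to u$ in $C^1_{\rm loc}(B_1)$ such that $D^2u_j$ and $\cof D^2u_j$ are bounded in $L^1_{\rm loc}(B_1)$. In particular $Du\in BV_{\rm loc}$.
\end{proposition}
\begin{proof}
Let $v=u-\frac12\tan\Theta\,|x|^2$. Let $v^\ep$ and $v_\ep$ be its sup- and inf-convolutions with kernel $|x|^2/2\ep$. For small $\ep$ we have $v^\ep-\sqrt\ep<v<v_\ep+\sqrt\ep$. Let $w$ minimize the Dirichlet energy in $B_1$ with boundary values $v$, subject to
\[
v^\ep-\sqrt\ep\le w\le v_\ep+\sqrt\ep .
\]
The lower obstacle is semi-convex and the upper one is semi-concave. So $\Delta w$ is bounded, by the Lewy--Stampacchia inequality, and $w\in W^{2,p}_{\rm loc}$ for all $p<\infty$.

Off the contact sets, $w$ is harmonic. Almost everywhere on the lower contact set, $\Delta w\le0$ and $D^2w\ge D^2v^\ep$, so that $F(D^2w+\tan\Theta\,I)\ge\Theta$. The reverse inequalities hold on the upper contact set. Thus Lemma \ref{lem:alg} applies to $D^2w$ almost everywhere.

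At a contact point $x$ we have $Dw(x)=Dv(\xi)$ for some $\xi$ with $|\xi-x|\le C\ep$. Given $B_{2r}(x_0)\subset B_1$, let $h$ be $w$ minus the tangent plane of $v$ at $x_0$, and let $\zeta$ be a cutoff function for $B_r(x_0)$. Then $\zeta^2|Dh|^2+Cr^{-2}h^2$ is subharmonic off the contact sets. The maximum principle gives
\[
|Dw(x_0)-Dv(x_0)|\le C\operatorname*{osc}_{B_{2r}(x_0)}Dv+C\sqrt\ep/r .
\]
Hence $w\to v$ in $C^1_{\rm loc}$. The $L^1$ bounds now follow from Lemma \ref{lem:alg} and the identity
\[
2\int\zeta\,\sigma_2(D^2w)=\int\big(\zeta_{ij}w_iw_j-\Delta\zeta\,|Dw|^2\big),\qquad\zeta\in C_c^\infty(B_1).
\]
Finally, mollify $w$ slightly and add back the quadratic.
\end{proof}

Let $T_j$ be the current given by the graph of $Du_j$. The masses of $T_j\res\dd x_k$ are locally bounded. Every $3$-form is an exact form plus terms containing some $\dd x_k$, and this decomposition preserves compact support in $x$. So a subsequence of $T_j$ converges weakly to a current $T$. It is a cycle supported in $\Gamma_u$, it annihilates the symplectic form, each $T\res\dd x_k$ has locally finite mass, and
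\begin{equation}\label{eq:proj}
T(\varphi\,\dd x_1\wedge\dd x_2\wedge\dd x_3)=\int\varphi(x,Du(x))\,\dd x .
\end{equation}

The next proof rests on a simple relative of Fu's uniqueness theorem \cite{Fu}.

\begin{lemma}\label{lem:slice}
Let $\theta(x)$ be $x_k$ or $|x-a|$. For almost every $r$, a subsequence of the graphs of $Du_j$ over $\{\theta=r\}$ has locally bounded area and converges to an integral cycle $T_r$. Moreover $T\res\dd\theta=\int T_r\,\dd r$.
\end{lemma}
\begin{proof}
We first show the following. Let $S$ be a $d$-cycle of locally finite mass, supported on the graph of a continuous map over a smooth $d$-manifold. If its projection to the manifold is zero, then $S=0$. This is clear for $d=0$. For $d\ge1$ take local coordinates $\xi$. By induction the slices of $S$ by each $\xi_i$ vanish, so $S\res\dd\xi_i=0$. Since $\partial S=0$, it follows that $S(\chi(\xi)\,\dd y_{i_1}\wedge\dots\wedge\dd y_{i_d})=0$ for every test function $\chi$. Functions of $\xi$ are dense in the continuous functions on the graph, so $S=0$.

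The first assertion of the lemma follows from Fatou's lemma and the Federer--Fleming compactness theorem. Next, $T\res\dd\theta$ remains a cycle when multiplied by any smooth function of $\theta$. So it disintegrates into cycles supported over the level sets of $\theta$. By \eqref{eq:proj} and the previous paragraph, these cycles vanish for the singular part of the marginal, and they agree with $T_r$ for the absolutely continuous part.
\end{proof}

\subsection{Local maxima}
Fix a symmetric matrix $Q$ with $F(Q)>\Theta+\pi$, and put
\[
f_p(x)=u(x)-\tfrac12Qx\cdot x+p\cdot x,\qquad\pi_Q(x,y)=Qx-y .
\]
The critical points of $f_p$ correspond to the points of $\Gamma_u\cap\{\pi_Q=p\}$. Define a measure on $\Gamma_u$ by
\[
\mu_Q(A)=\int_{\R^3}\#\{x:\ f_p\text{ has a local maximum at }x,\ (x,Du(x))\in A\}\,\dd p .
\]

\begin{lemma}\label{lem:max}
The measure $\mu_Q$ is locally finite. It is absolutely continuous with respect to $\mathcal H^3$ on a countably rectifiable set. At $\mu_Q$-almost every point, the tangent plane of this set is a limit of graphs of matrices $M\le Q$ with $F(M)\ge\Theta$.
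\end{lemma}
\begin{proof}
For each closed rational ball $K\subset B_1$, the function $m_K(p)=\max_Kf_p$ is convex. For almost every $p$ all the $m_K$ are twice differentiable. Each local maximum point of $f_p$ is then $x(p)=Dm_K(p)$ for some $K$ containing it in the interior. Thus $\mu_Q$ is carried by countably many disjoint Lipschitz graphs over measurable sets of slopes $p$.

Let $R=D^2m_K(p)\ge0$ and $\ep>0$. For small $h$ and $q$,
\[
f_p(x+h)\le m_K(p+q)-q\cdot(x+h)\le f_p(x)-q\cdot h+\tfrac12(R+\ep I)q\cdot q .
\]
Taking $q=(R+\ep I)^{-1}h$, we see that a quadratic with Hessian $M=Q-(R+\ep I)^{-1}$ touches $u$ from above. Hence $F(M)\ge\Theta$. As $\ep\to0$, the graph of $M$ tends to the tangent plane $\{(Rq,QRq-q):q\in\R^3\}$.

Since $F(M)\ge\Theta>-\pi/2$, we have $\lambda_2(M)\ge-C$. Therefore $\lambda_2(R)\ge c>0$, and $\operatorname{tr}\cof R\ge c^2$. The entry $(\cof R)_{11}$ is the Jacobian of
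\[
p\mapsto\big(x_2,\ x_3,\ Q_{11}x_1-u_1(x)\big),\qquad x=x(p).
\]
By the area formula and Banach's indicatrix theorem, its $\mu_Q$-integral over a cube is at most the total variation of $Q_{11}x_1-u_1$ in the direction $x_1$ on that cube. This is finite by Proposition \ref{prop:approx}. The other diagonal entries are treated in the same way.
\end{proof}

\subsection{Finiteness of the area}
Let $B=B_r(a)\Subset B_1$ with $r$ as in Lemma \ref{lem:slice}, and pass to the subsequence given there. The degrees $d_j(p)=\deg(Qx-Du_j,B,p)$ are bounded in $BV(\R^3)$. They converge in $L^1$ to the integer-valued function $d_B$ with compact support whose boundary, as a current, is $\pi_{Q\#}T_r$.

\begin{proposition}\label{prop:degree}
For almost every $p$, the number of local maximum points of $f_p$ in $B$ is at least $d_B(p)$.
\end{proposition}
\begin{proof}
Write $f=f_p$ and $f_j=u_j-\frac12Qx\cdot x+p\cdot x$, and let $\mathbf n$ be the outer normal of $\partial B$. For almost every $p$ there are $\sigma>0$ and a further subsequence such that:
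\begin{enumerate}
\item $d_j(p)=d_B(p)$, and $f_j$ and $f_j|_{\partial B}$ are Morse functions;
\item $|\partial_{\mathbf n}f_j|>\sigma$ at every critical point of $f_j|_{\partial B}$;
\item the critical set $Y$ of $f|_{\partial B}$ is totally disconnected.
\end{enumerate}
Here (1) follows from $L^1$ convergence and Sard's theorem. The slopes violating (2) form the image of $\partial B\times[-\sigma,\sigma]$ under $Qx-Du_j(x)+s\mathbf n$. By the area bound on $\partial B$, this image has measure at most $C\sigma$, and Fatou's lemma gives (2). For (3), note that $Du|_{\partial B}$ is continuous and $BV$. So it is a rectifiable curve on almost every circle $\partial B\cap\{x_k=c\}$. The slopes for which $Y$ meets such a circle form a null set. Hence, for almost every $p$, the set $Y$ misses a dense family of these circles for each $k$.

\emph{Step 1: two zones.} By (3) there is an open and closed subset $Y_1$ of $Y$ with
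\[
Y\cap\{\partial_{\mathbf n}f\ge\sigma/2\}\subset Y_1\subset\{\partial_{\mathbf n}f>0\}.
\]
Let $Y_2$ consist of the zeros of $Df$ in $\overline B$ and the points of $Y\setminus Y_1$ with $\partial_{\mathbf n}f\ge0$. The sets $Y_1,Y_2$ are compact and disjoint. Let $U_1,U_2$ be small neighborhoods of them with disjoint closures.

As $c$ decreases, $\overline B\cap\{f_j\ge c\}$ changes by attaching one cell at each interior critical point of $f_j$, and one at each critical point of $f_j|_{\partial B}$ with $\partial_{\mathbf n}f_j>0$. The dimension $k$ of the cell is the number of positive eigenvalues of the relevant Hessian. For large $j$, by (2), the boundary points in this list lie in $U_1$ and the interior points lie in $U_2$. Also
\begin{equation}\label{eq:count}
d_B(p)=\sum_{\text{interior points}}(-1)^k .
\end{equation}

\emph{Step 2: pairing.} After an arbitrarily small perturbation, the critical values are distinct. Consider the Morse complex generated by the listed points \cite{La}, filtered by $f_j$. It defines the persistence pairing \cite{Ba}. Every point except the global maximum belongs to one pair. In a pair, a $k$-cell creates a homology class and a $(k+1)$-cell at a lower level kills it. We call the difference of the two levels the \emph{length} of the pair.

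There is $\beta>0$, independent of $j$, such that a pair with one point in each zone has length at least $\beta$. To see this, note that on $\overline B\setminus(U_1\cup U_2)$ there is a bounded smooth vector field $X$ that points into $B$ along $\partial B$ and satisfies $Xf\ge c_0>0$. For large $j$, we can build the Morse complex from a gradient-like field that is arbitrarily close to $X$ on this set. Then $f_j$ changes by at least a fixed $\beta$ along any trajectory from one zone to the other. So, over any interval of levels shorter than $\beta$, the filtered complex is the direct sum of its parts in $U_1$ and $U_2$. The pairs within an interval of levels are determined by the complex over that interval. Hence pairs shorter than $\beta$ stay in one zone.

If $|f_j-f|<\beta/4$, then
\[
\{f_j\ge c+\beta/2\}\subset\{f>c+\beta/4\}\subset\{f_j\ge c\}.
\]
By Lemma \ref{lem:adm} and Proposition \ref{prop:acyclic}, every pair of length at least $\beta$ therefore consists of a $0$-cell and a $1$-cell. Pairs of interior points cancel in \eqref{eq:count}. Consequently $f_j$ has at least $d_B(p)$ interior local maxima, each of which is the global maximum or belongs to a pair of length at least $\beta$.

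\emph{Step 3: the limit.} Each such point $x$ is the highest point of its component of $\overline B\cap\{f_j>f_j(x)-\beta\}$. So it is the unique maximum point of $f_j$ in $\overline B\cap B_{r_1}(x)$, where $r_1>0$ is independent of $j$. Passing to the limit, we obtain at least $d_B(p)$ distinct local maxima of $f|_{\overline B}$, and $Df=0$ at each of them.

Suppose that one of them, $x$, lies on $\partial B$. By (3), $x$ has arbitrarily small neighborhoods in $\partial B$ on whose boundary $f<f(x)$. Then $f_j|_{\partial B}$ has local maxima that tend to $x$. Since $Df(x)=0$, this contradicts (2).
\end{proof}

We write $\dd\pi_Q$ for the pullback of $\dd p_1\wedge\dd p_2\wedge\dd p_3$ by $\pi_Q$.

\begin{proposition}\label{prop:integral}
$T$ is a locally integral cycle, and $T\res\dd\pi_Q\le\mu_Q$.
\end{proposition}
\begin{proof}
Let $\psi(p)\ge0$ be a test function, and let $\chi=\chi(|x-a|)$ be a radially nonincreasing test function. Write $\psi\,\dd p$ as the differential of a $2$-form. From $\partial T=0$, Lemma \ref{lem:slice} and Proposition \ref{prop:degree} we get
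\begin{equation}\label{eq:key}
T\big(\chi\,\psi(\pi_Q)\,\dd\pi_Q\big)=\int-\chi'(r)\int\psi\,d_{B_r(a)}\,\dd p\,\dd r\le\int\chi\,\psi(\pi_Q)\,\dd\mu_Q .
\end{equation}
The functions $(x,\pi_Q)$ are linear coordinates on $\R^6$, and the products $\chi\psi$ include mollifiers. Hence $T\res\dd\pi_Q\le\mu_Q$ as distributions. By Lemma \ref{lem:max}, $T\res\dd\pi_Q$ is a Radon measure. Every other component of $T$ in these coordinates involves some $\dd x_k$. So $T$ is locally normal.

We now apply White's theorem \cite{Wh}: a flat chain of finite mass is rectifiable if almost all of its $0$-dimensional slices by coordinate projections are rectifiable. A slice by a projection involving some $x_k$ is a slice of an integral current, by Lemma \ref{lem:slice}. By the equality in \eqref{eq:key}, almost every slice by $\pi_Q$ gives integer mass to $B_r(a)$ for all rational $a$ and almost all $r$. It is therefore a locally finite sum of Dirac masses with integer weights. Thus $T$ is rectifiable with integer multiplicities.
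\end{proof}

\subsection{The phase}

\begin{proposition}\label{prop:phase}
$T$ is calibrated by $\operatorname{Re}(e^{-i\Theta}\dd z)$. Almost every nonvertical tangent plane is the graph of a matrix $H$ with $F(H)=\Theta$.
\end{proposition}
\begin{proof}
At $\|T\|$-almost every point, the oriented tangent plane $\tau$ is Lagrangian. Let $E$ be its projection to $x$-space and let $k=3-\dim E$. For a suitable positive orthonormal basis $e_i$, the plane $\tau$ has the basis
\[
(e_i,h_ie_i)\quad(i\le3-k),\qquad(0,-e_i)\quad(i>3-k).
\]
Let $H=\operatorname{diag}(h_i)$ on $E$ and $F(H)=\sum\arctan h_i$. Let $\kappa=\pm1$ be the orientation of $\tau$ relative to this basis. Up to positive factors,
\[
\dd\pi_Q(\tau)=\kappa\det(Q|_E-H),\qquad\dd z(\tau)=\kappa\,e^{i(F(H)-k\pi/2)} .
\]

On the set where $\dd\pi_Q(\tau)>0$, Proposition \ref{prop:integral} gives $\|T\|\ll\mu_Q$. By Lemma \ref{lem:max}, $\tau$ is there a limit of graphs of matrices $M\le Q$ with $F(M)\ge\Theta$. Since $M\le Q$, the $k$ unbounded eigenvalues tend to $-\infty$. Let $Q$ run through a countable dense set. We find that, almost everywhere, for every symmetric form $G$ on $E$,
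\begin{equation}\label{eq:rule}
\left.\begin{aligned}F(G)+k\pi/2&>\Theta+\pi\\ \kappa\det(G-H)&>0\end{aligned}\right\}
\quad\Longrightarrow\quad H\le G\ \text{ and }\ F(H)\ge\Theta+k\pi/2 .
\end{equation}
The same argument applies to $-u$. So \eqref{eq:rule} also holds after the reflection $(H,\Theta,\kappa)\mapsto(-H,-\Theta,(-1)^k\kappa)$.

\emph{Case $\kappa=1$.} Taking $G$ large gives $F(H)\ge\Theta+k\pi/2$. Since $\Theta>-\pi/2$, this forces $k\le1$. If $k=0$, the reflection gives $F(H)=\Theta$. If $k=1$ and $F(H)>\Theta+\pi/2$, then $G=H-\ep I$ violates \eqref{eq:rule} for small $\ep$, because $\dim E=2$. So $F(H)=\Theta+k\pi/2$.

\emph{Case $\kappa=-1$, $k$ odd.} The reflection reduces this to the first case. Thus $k=1$ and $F(H)=\Theta-\pi/2$.

\emph{Case $\kappa=-1$, $k$ even.} By \eqref{eq:proj} we have $k\ne0$, so $k=2$ and $H$ is a number. If $F(H)>\Theta$, then $G=H-\ep$ violates \eqref{eq:rule}. By reflection, $F(H)=\Theta$.

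In each case $\dd z(\tau)$ is a positive multiple of $e^{i\Theta}$. For an oriented Lagrangian plane this is the calibration condition \cite{HL}.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:reg}}\label{sec:proofs}

\subsection{Regularity of the gradient graph}
By Proposition \ref{prop:phase}, $T$ is area-minimizing. By \eqref{eq:proj}, its support is all of $\Gamma_u$. Almgren's theorem \cite{Al} says that the support of an area-minimizing integral $3$-cycle is an analytic submanifold outside a closed set of dimension at most one.

On a component of the regular part, the multiplicity of $T$ is constant and the Jacobian of the projection to $x$-space is analytic. The projection of this component is open, so the Jacobian does not vanish identically. Then \eqref{eq:proj} shows that the multiplicity is one. Moreover, the Jacobian vanishes only on an $\mathcal H^3$-null set. The measures $\partial_{ij}u$ are projections of components of $T$, so they are absolutely continuous. This proves Theorem \ref{thm:main}. \hfill\qed

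\subsection{Regularity of the potential}
We use a geometric form of an argument of Bhattacharya and Shankar \cite[Theorem 4.1]{BS}, which also appears in \cite{Fan}. Suppose that $\Gamma_u$ is smooth near a point and has a vertical tangent vector there. Take a smooth curve $(x(s),y(s))$ in $\Gamma_u$ with $\dot x(0)=0$ and $|\dot y(0)|=1$. Then $x(s)-x(-s)=O(s^3)$. So for small $s>0$,
\[
s\le|y(s)-y(-s)|\le C|x(s)-x(-s)|^\alpha\le Cs^{3\alpha}.
\]
This is impossible when $\alpha>1/3$. The projection is therefore a local diffeomorphism at each regular point of $\Gamma_u$, and $u$ is analytic there. The converse is clear, and the dimension bound follows from Theorem \ref{thm:main}.

If $u$ is semi-convex, the Lewy--Yuan rotation \cite{CSY} writes $\Gamma_u$ as the gradient graph of a $C^{1,1}$ function. Vertical tangent planes occur only on a null set. So by Proposition \ref{prop:phase}, this function solves \eqref{eq:slag} almost everywhere with a constant phase. Such solutions are smooth in dimension three \cite{Yu}, and hence $\Gamma_u$ has no singular point. This proves Theorem \ref{thm:reg}. \hfill\qed

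\subsection{An example without semi-convexity}\label{sec:example}
As in \cite{NV,WY1}, we start from the Cauchy--Kovalevskaya theorem. Let $w(y_1,y_2,t)$ solve $\Delta w=\det D^2w$ near the origin, with
\[
w(y,0)=\tfrac1{12}(y_1^4-y_2^4)+\tfrac12(y_1^2y_2^4-y_1^4y_2^2),\qquad w_t(y,0)=y_1y_2 .
\]
Let $a$ and $b$ be the averages of $y_1^2+y_2^4$ and $y_2^2+y_1^4$ over a horizontal segment near the origin. The averages of $w_{11}$, $w_{22}$ and $w_{12}$ over this segment are
\[
(1+o(1))a+O(t^2),\qquad-(1+o(1))b+O(t^2),\qquad(1+o(1))t+o(\sqrt{ab}).
\]
So the average of $D_y^2w$ has determinant at most $-\frac12(ab+t^2)$. Hence $(y,t)\mapsto x=(D_yw,t)$ is a homeomorphism near the origin, and a diffeomorphism away from it.

The function $u(x)=x_1y_1+x_2y_2-w$ has $Du=(y,-w_t)$, so it is $C^1$. Away from the origin, the equation for $w$ gives $F(D^2u)\in\pi\mathbb Z$. Since $D^2u$ is indefinite there, $F(D^2u)=0$. Finally,
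\[
u(x_1,0,0)=c|x_1|^{4/3},\qquad u(0,x_2,0)=-c|x_2|^{4/3},\qquad c>0 .
\]
No $C^2$ function touches $u$ at the origin from either side. Thus $u$ is a $C^1$ viscosity solution with phase zero that is neither semi-convex nor semi-concave.

\end{document}
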